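\documentclass[letterpaper,11pt]{article}
\usepackage{parskip,amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mand}{\quad\text{and}\quad}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Ergodicity and Equipartition in FPUT Systems with Random Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Fermi-Pasta-Ulam-Tsingou rings of $N$ particles with unequal masses. For hard points and $N\ge6$ we show that the motion at fixed energy and momentum is ergodic, and in fact weakly mixing, if and only if the masses are not all equal. For independent masses with a continuous distribution, weak mixing holds almost surely for every $N\ge3$. For Toda, Morse and Lennard-Jones springs we deduce equipartition of energy in the high energy limit. These results come from a description of all eigenfunctions of the billiard flow in an arbitrary polyhedron of any dimension. The proof pairs an energy identity for spherical harmonics with a cutoff adapted to long trajectories.
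\end{abstract}

\section{Introduction}

We prove the ergodic hypothesis for hard interactions, and high energy equipartition for steep smooth ones, in the Fermi-Pasta-Ulam-Tsingou (FPUT) ring
\begin{equation}\label{FPUT}
m(j)\ddot u(j)=k(j)V'\big(u(j+1)-u(j)\big)-k(j-1)V'\big(u(j)-u(j-1)\big).
\end{equation}
The ring has $N\ge3$ particles and length $\ell$, so that $u(j+N)=u(j)+\ell$. The masses $m(j)$ and springs $k(j)$ are positive and $N$-periodic, and the main example is that of independent and identically distributed (i.i.d.) masses. We call $V$ \emph{hard} if it vanishes on an interval and is infinite outside it. In that case \eqref{FPUT} means free motion with elastic collisions, and the interval $(0,\infty)$ gives the hard point gas. The \emph{steep} potentials, defined in Section \ref{equi sec}, include those of Toda, Morse and Lennard-Jones.

McGinnis and Wright \cite{MW} showed that in the linear lattice with random coefficients, waves of length $1/\ep$ follow a wave equation for times of order $1/\ep$. They asked what describes the motion at later times, and whether that description must be statistical. Nonlinear random lattices have since been studied on longer finite time scales \cite{MW2,HMWW}. The question about infinite time goes back to the experiment of Fermi, Pasta, Ulam and Tsingou \cite{FPU}, who expected the energy of a long wave to end up equally shared among all modes. This cannot happen in the linear lattice, and KAM theory obstructs it for uniform rings at low energy \cite{Rink}. Casati and Ford looked for it numerically in Toda and hard point systems with unequal masses \cite{CF1,CF2}. Hard chains with unequal masses are now standard models of one-dimensional fluids, whose thermalization is taken as a hypothesis \cite{Spohn}.

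The ergodicity of hard balls in two or more dimensions \cite{Sinai,Simanyi} rests on the curvature of the balls. On a line there is no curvature, and the gas is a billiard in a simplex of dimension $N-1$. The theorems we know of concern the planar case $N=3$. Kerckhoff, Masur and Smillie \cite{KMS} proved ergodicity for a dense $G_\delta$ set of polygons, Vorobets \cite{Vorobets} for polygons whose angles are extremely well approximable by rational multiples of $\pi$, and Chaika and Forni \cite{ChF} proved weak mixing for a dense $G_\delta$ set. See \cite{Gutkin} for a survey. We also recall an announcement by OpenAI \cite{OpenAI} of ergodicity and weak mixing for all triangles with an irrational angle, by means of angular Fourier series, smoothing and localization to long trajectory segments. We quote it from memory and have not been able to check it. The triangular case and that general plan should be credited there, although no step below relies on it. What we claim as new is the case of arbitrary dimension and its consequences for \eqref{FPUT}. As far as we know, the hard point gas had not been proved ergodic for any choice of masses with $N\ge4$.

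Our main results are the following. Fix the energy $E$ and set the total momentum to zero. If $V$ is hard and $N\ge6$, then
$$
\text{\eqref{FPUT} is ergodic}\iff\text{\eqref{FPUT} is weakly mixing}\iff\text{the masses are not all equal.}
$$
A single impurity of any size is enough, and there is no genericity or Diophantine condition. If $V$ is steep and the masses are as above, then time averages converge to microcanonical averages in mean square as $E\to\infty$. In particular each normal mode receives the same share of the energy. Throughout, $N$ is arbitrary but fixed, and we obtain no rate of convergence.

The idea is that an eigenfunction of a billiard with flat walls would be forced into a trivial form by a classical energy identity, that of Pestov, if only it were differentiable. We derive a truncated identity whose error, for an approximate eigenfunction, is the product of its residual and its spatial gradient. Because the edges of the table have codimension two, these two factors can be made to balance. The underlying calculus of spherical harmonics is due to Guillemin and Kazhdan \cite{GK} and Paternain, Salo and Uhlmann \cite{PSU}. Harmonic analysis of this type on flat surfaces with cone points goes back to Forni \cite{Forni}, see also \cite{FM}. We prove the parts that we use.

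Section \ref{identity sec} reduces \eqref{FPUT} to a billiard and derives the identity. Section \ref{smooth sec} builds the approximate eigenfunctions. The ergodic theorems, Theorems \ref{poly thm} and \ref{chain thm}, are in Section \ref{rigid sec}. Steep potentials are treated in Section \ref{equi sec}, and Section \ref{conc} lists some open questions.

\section{Unfolding and derivation of the energy identity}\label{identity sec}

\subsection{The billiard}
Put $x_j:=\sqrt{m(j)}\,(u(j)-j\ell/N)$. In the center of mass frame, $x$ belongs to
$$
\cE:=\Big\{x\in\R^N:\ \sum_j\sqrt{m(j)}\,x_j=0\Big\},
$$
a Euclidean space of dimension $d=N-1$. With indices taken modulo $N$, the vectors
\begin{equation}\label{roots}
\alpha_j:=\frac{e_{j+1}}{\sqrt{m(j+1)}}-\frac{e_j}{\sqrt{m(j)}}
\end{equation}
span $\cE$, sum to zero and are pairwise nonparallel. Equation \eqref{FPUT} becomes
\begin{equation}\label{newton}
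\ddot x=-\sum_jk(j)V'(\ell/N+\alpha_j\cdot x)\,\alpha_j,
\end{equation}
and the kinetic energy is $|\dot x|^2/2$. Suppose that $V$ is hard and vanishes on $(\ell/N+a,\ell/N+b)$, where $-\infty<a<0<b\le\infty$. Then \eqref{newton} is the billiard flow in the bounded convex polytope
\begin{equation}\label{table}
\Omega_N:=\{x\in\cE:\ a<\alpha_j\cdot x<b\text{ for all }j\}.
\end{equation}
The energy only sets the speed, which we normalize to one.

It costs nothing to treat a general table. A \emph{polyhedron} $\Omega\subset\R^d$, $d\ge2$, is a connected set which is the interior of a finite union of compact convex $d$-dimensional polytopes. Let $\cH$ be the finite set of hyperplanes spanned by their facets, and put
$$
\Sigma:=\bigcup_{H\ne H'\in\cH}H\cap H'\mand\rho(x):=\dist(x,\Sigma).
$$
We call $H\in\cH$ a \emph{wall} if it contains a point of $\partial\Omega\setminus\Sigma$. Near such a point $\Omega$ is one side of $H$. Write $\sigma_H$ for the reflection in $H$ and $R_H$ for its linear part. The billiard flow acts on $\Omega\times\Sp$, where $\Sp$ is the unit sphere of $\R^d$, and preserves the product $\mu$ of the normalized volume measures.

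To dispose of boundary conditions, glue two copies of $\overline\Omega\setminus\Sigma$ along $\partial\Omega\setminus\Sigma$. The result is a flat manifold $D$ without boundary. A chart across a wall $H$ uses the point $x$ on one copy and $\sigma_Hx$ on the other, and all changes of chart are Euclidean isometries. The function $\rho$ is $1$-Lipschitz on $D$, and the sets $D_s:=\{\rho\ge s\}$ are compact for $s>0$. Since $\cH$ is finite, there is $\kappa\ge1$ such that a small ball $B(x,s)$ with $\rho(x)\ge\kappa s$ meets at most one member of $\cH$. Hence, for small $s$,
\begin{equation}\label{balls}
\text{every ball of radius $s$ in $D$ with center in $D_{\kappa s}$ is a Euclidean ball.}
\end{equation}
Let $SD$ be the unit tangent bundle of $D$, with its normalized volume again denoted by $\mu$. Because $\Sigma$ has codimension two,
\begin{equation}\label{codim}
\mu\{\rho<s\}\le Cs^2.
\end{equation}
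The geodesic flow $\Phi_t$ on $SD$ reads $(x,v)\mapsto(x+tv,v)$ in charts. It preserves $\mu$ where it is defined, and a geodesic can end in finite time only if $\rho\to0$ along it. It projects to the billiard flow.

In a chart, let $\nabla=(\partial_1,\dots,\partial_d)$ be the gradient in $x$ at fixed $v$, and let $X:=v\cdot\nabla$. An eigenfunction of the billiard flow with frequency $\lambda\in\R$ lifts to a distributional solution on $SD$ of
\begin{equation}\label{eigen}
Xf=i\lambda f.
\end{equation}
Unless marked otherwise, norms and inner products are those of $L^2(SD,\mu)$. We let $\cT$ be the space of compactly supported $u\in L^2(SD)$ with $\nabla u\in L^2$. No regularity in $v$ is ever required.

\subsection{Spherical harmonics}
Let $\cY_n\subset L^2(\Sp)$ be the space of harmonic homogeneous polynomials of degree $n$. Put $c_n:=2n+d-2$ and $\mathsf D_j:=\partial/\partial v_j$. For $p\in\cY_n$ we have $v_jp=a_j^+p+a_j^-p$ on $\Sp$, where
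\begin{equation}\label{ladder}
a_j^-p:=\frac{\mathsf D_jp}{c_n}\in\cY_{n-1}\mand a_j^+p:=v_jp-\frac{|v|^2\mathsf D_jp}{c_n}\in\cY_{n+1}.
\end{equation}
Terms in which a constant is differentiated are read as zero. Since multiplication by $v_j$ is symmetric, $a_j^-$ is the adjoint of $a_j^+$.

For a function $u$ on $SD$ let $u_n$ be its component in $\cY_n$, and set
$$
X_\pm:=\sum_ja_j^\pm\partial_j,\quad\text{so that}\quad X=X_++X_-.
$$
These definitions do not depend on the chart, since $X_\pm u_n=(Xu_n)_{n\pm1}$. A partition of unity and integration by parts give
\begin{equation}\label{adjoint}
\ip{X_+u}{w}=-\ip{u}{X_-w}\quad\text{for }u,w\in\cT.
\end{equation}
The next lemma is the flat case of estimates in \cite{GK,PSU}.

\begin{lemma}\label{harm lemma}
Let $u\in\cT$ and put $A_n:=\|X_+u_n\|^2$, $B_n:=\|X_-u_n\|^2$ and $G_n:=\|\nabla u_n\|^2$. Then
\begin{equation}\label{weitz}
c_{n+1}A_n-c_{n-1}B_n=G_n\quad\text{for }n\ge0
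\end{equation}
and
\begin{equation}\label{beurling}
B_n\le\big(1+(n+1)^{-2}\big)A_n\quad\text{for }n\ge2.
\end{equation}
\end{lemma}

\begin{proof}
On $\cY_n$ the formulas \eqref{ladder} give
\begin{align*}
c_{n+1}a_i^-a_j^+&=\delta_{ij}+v_j\mathsf D_i-\frac{2}{c_n}v_i\mathsf D_j-\frac{|v|^2}{c_n}\mathsf D_i\mathsf D_j,\\
c_{n-1}a_i^+a_j^-&=\frac{c_{n-1}}{c_n}v_i\mathsf D_j-\frac{|v|^2}{c_n}\mathsf D_i\mathsf D_j.
\end{align*}
As $c_{n-1}+2=c_n$, the difference is $\delta_{ij}+L_{ij}$ with $L_{ij}:=v_j\mathsf D_i-v_i\mathsf D_j$. So if $w\in\cT$ is supported in one chart,
$$
c_{n+1}\ip{X_+u_n}{X_+w_n}-c_{n-1}\ip{X_-u_n}{X_-w_n}-\ip{\nabla u_n}{\nabla w_n}=\sum_{i,j}\ip{L_{ij}\partial_ju_n}{\partial_iw_n}.
$$
Each $L_{ij}$ is a constant matrix on $\cY_n$. Integration by parts exchanges $\partial_i$ and $\partial_j$, while $L_{ij}=-L_{ji}$, so the right side vanishes. The left side does not depend on the chart. By a partition of unity it vanishes for every $w\in\cT$, and $w=u$ gives \eqref{weitz}.

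Next define $T_\pm:(\cY_n)^d\to\cY_{n\pm1}$ by $T_\pm h:=\sum_ja_j^\pm h_j$. On $\cY_l$ with $l\ge1$, Euler's relation and harmonicity give $\sum_ja_j^+a_j^-=l/c_l$ and $\sum_ja_j^-a_j^-=0$. Since $\sum_j v_j^2=1$, we also have $\sum_ja_j^-a_j^+=1-l/c_l$. Thus for $n\ge2$,
$$
T_+T_+^*=\frac{n+1}{c_{n+1}},\qquad T_-T_-^*=\frac{n+d-3}{c_{n-1}},\qquad T_-T_+^*=0.
$$
In other words, $T_+^*$ and $T_-^*$ are multiples of isometries with orthogonal ranges. Bessel's inequality, applied at each point to $h=\nabla u_n$, gives
$$
\frac{c_{n+1}A_n}{n+1}+\frac{c_{n-1}B_n}{n+d-3}\le G_n.
$$
Eliminating $G_n$ with \eqref{weitz}, we get $B_n\le\theta_nA_n$, where
$$
\theta_n=\frac{(2n+d)\,n\,(n+d-3)}{(2n+d-4)(n+1)(n+d-2)}=1-\frac{(d-2)(d-4)}{(2n+d-4)(n+1)(n+d-2)}.
$$
This exceeds one only when $d=3$, and then it equals $1+(2n-1)^{-1}(n+1)^{-2}$.
\end{proof}

\subsection{The energy identity}
Summing \eqref{weitz} over $n$ would produce Pestov's identity. Its weights grow with $n$, which costs a derivative in $v$. We therefore flatten the weights, leaving just enough growth to absorb the factor in \eqref{beurling}. For an integer $K\ge3$ put
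$$
g_n:=2n+d-3\quad(0\le n\le K)\mand g_{n+1}:=(1+n^{-2})g_n\quad(n\ge K).
$$
This sequence is bounded. If $K$ is large enough in terms of $d$, as we assume from now on, then
\begin{equation}\label{weights}
0\le g_{n+1}-g_n\le2\quad(n\ge0)\mand g_{n+1}\ge\big(1+(n+1)^{-2}\big)g_n\quad(n\ge K-1).
\end{equation}
Let $\bar g_n:=(g_n+g_{n+1})/2$. Omitting terms with a negative index, define
\begin{align*}
(Mu)_n&:=g_nX_+u_{n-1}-g_{n+1}X_-u_{n+1},\\
P(u,w)&:=\sum_{n\ge0}\Big[\bar g_{n+1}\ip{X_+u_n}{X_+w_n}-\bar g_{n-1}\ip{X_-u_n}{X_-w_n}\Big],\\
Q(u,w)&:=\sum_{n\ge0}\frac{g_{n+1}-g_n}{2}\ip{u_n}{w_n}.
\end{align*}
All three are local in $x$. At each $x$, the functions $X_+u_n$ and $X_-u_n$ are orthogonal in $L^2(\Sp)$ and their sum is $v\cdot\nabla u_n$. Together with \eqref{weights} this gives
\begin{equation}\label{bounds}
\|Mu\|\le C_K\|\nabla u\|,\qquad|P(u,w)|\le C_K\|\nabla u\|\|\nabla w\|,\qquad0\le Q(u,u)\le\|u\|^2,
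\end{equation}
and the same bounds hold when $x$ is restricted to any subset of $D$.

\begin{proposition}\label{identity}
For $u,w\in\cT$ and $\lambda\in\R$,
\begin{equation}\label{main id}
P(u,w)=Q(Xu,Xw)+\tfrac12\ip{(X-i\lambda)u}{Mw}+\tfrac12\ip{Mu}{(X-i\lambda)w}
\end{equation}
and
\begin{equation}\label{coercive}
P(u,u)\ge\sum_{n\le K-2}\|\nabla u_n\|^2.
\end{equation}
In \eqref{main id} it is enough that $w$ and $\nabla w$ be square integrable near the support of $u$.
\end{proposition}

\begin{proof}
By \eqref{adjoint},
$$
\ip{Mu}{w}=\sum_{n\ge1}g_n\big[\ip{X_+u_{n-1}}{w_n}+\ip{u_n}{X_+w_{n-1}}\big]=\ip{u}{Mw}.
$$
So the two terms with $\lambda$ in \eqref{main id} cancel, and we may take $\lambda=0$. Fix $n$, put $y:=X_+u_{n-1}$ and $z:=X_-u_{n+1}$, and define $y',z'$ from $w$ in the same way. Then $(Xu)_n=y+z$, and expanding both sides shows that
\begin{multline*}
\tfrac12\ip{y+z}{g_ny'-g_{n+1}z'}+\tfrac12\ip{g_ny-g_{n+1}z}{y'+z'}\\
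=\bar g_n\big(\ip{y}{y'}-\ip{z}{z'}\big)-\frac{g_{n+1}-g_n}{2}\ip{y+z}{y'+z'}.
\end{multline*}
The sum over $n$ is \eqref{main id}. The last assertion follows on multiplying $w$ by a cutoff in $x$.

The $n$th term of $P(u,u)$ is $\bar g_{n+1}A_n-\bar g_{n-1}B_n$. For $n\le K-2$ we have $\bar g_{n\pm1}=c_{n\pm1}$, so this term equals $G_n$ by \eqref{weitz}. For $n\ge K-1$, the definition of $g_{n+2}$ and \eqref{weights} give
$$
\bar g_{n+1}\ge\big(1+(n+1)^{-2}\big)\bar g_n\ge\big(1+(n+1)^{-2}\big)\bar g_{n-1}>0,
$$
so the term is nonnegative by \eqref{beurling}.
\end{proof}

\section{Smoothing estimates}\label{smooth sec}
A solution of \eqref{eigen} is merely measurable, so it must be smoothed and cut off before it can be used in Proposition \ref{identity}. In this section, constants $C$ depend only on $\Omega$ and on the choice of a mollifier, and $\ep>0$ is small.

\subsection{Mollification}
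Fix a smooth radial probability density $\zeta$ on $\R^d$ supported in $\{|y|\le1/(8\kappa)\}$. For $x\in D_{\ep/2}$, use the Euclidean ball around $x$ provided by \eqref{balls} to define
$$
(S_\ep u)(x,v):=\int\zeta(y)\,u(x-\ep y,v)\,dy.
$$
Since $\zeta$ is radial, the choice of coordinates is immaterial. If $u$ is supported over $D_\ep$, then $S_\ep u$ is supported over $D_{7\ep/8}$ and we extend it by zero. Let $\|\cdot\|_\ep$ be the $L^2$ norm over $D_{\ep/2}$.

\begin{lemma}\label{mollify}
Let $u\in L^2(SD)$.
\begin{enumerate}
\item[(a)] We have $\|S_\ep u\|_\ep+\ep\|\nabla S_\ep u\|_\ep\le C\|u\|$. Moreover $\|S_\ep u-u\|_\ep+\ep\|\nabla S_\ep u\|_\ep\to0$ as $\ep\to0^+$.
\item[(b)] If $Xu\in L^2$ then $XS_\ep u=S_\ep Xu$. If $\nabla u\in L^2$ then $\|\nabla S_\ep u\|_\ep\le C\|\nabla u\|$.
\item[(c)] If $u,w\in\cT$ and $w$ is supported over $D_\ep$, then $S_\ep w\in\cT$ and $P(S_\ep w,u)=P(w,S_\ep u)$.
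\end{enumerate}
\end{lemma}

\begin{proof}
The $L^2(\Sp)$ norms of $S_\ep u(x,\cdot)$ and $\ep\nabla S_\ep u(x,\cdot)$ are at most $C\ep^{-d}$ times the integral of $\|u(y,\cdot)\|_{L^2(\Sp)}$ over the ball of radius $\ep$ around $x$. Every such ball in $D$ has volume at most $C\ep^d$, so Schur's test gives the bound in (a). The limit in (a) is clear for smooth compactly supported $u$, and follows in general by density.

In a chart, $S_\ep$ is a convolution in $x$, so it commutes with each $\partial_j$ and with all operators acting on $v$ alone. This and Schur's test give (b). For (c), use a partition of unity to write $w$ as a finite sum of functions supported in balls of radius $\ep/(8\kappa)$ with centers in $D_\ep$. For each summand, both sides are computed within one Euclidean ball, by \eqref{balls}. There the identity holds because convolution with an even function is symmetric and commutes with $X_\pm$ and with the projections onto $\cY_n$.
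\end{proof}

\subsection{A cutoff along trajectories}
A cutoff depending only on $\rho(x)$ would have a large derivative along the flow. We use one which begins to switch off long before the trajectory comes near $\Sigma$.

\begin{lemma}\label{cutoff}
For $L\ge1$ there is a measurable $\chi:SD\to[0,1]$, supported over $D_\ep$ and locally Lipschitz in $x$, such that
$$
|\nabla\chi|\le\frac1\ep,\qquad|X\chi|\le\frac1L\mand\mu\{\chi<1\}\le C\ep L.
$$
\end{lemma}

\begin{proof}
Regard $\rho$ as a function on $SD$ and put
$$
\Delta(z):=\inf_t\left[\frac{\rho(\Phi_tz)}{\ep}+\frac{|t|}{L}\right]\mand\chi:=\min\{1,(\Delta-1)_+\}.
$$
The infimum is over the times at which $\Phi_tz$ is defined. The function $\Delta$ is upper semicontinuous, hence measurable. Taking $t=0$ shows that $\chi=0$ where $\rho\le\ep$. Also $|\Delta(\Phi_sz)-\Delta(z)|\le|s|/L$, which gives the bound on $X\chi$.

For the gradient, let $z_s=(x+se,v)$, $0\le s\le h$, be a segment in a chart, with $|e|=1$. As long as all the geodesics $\Phi_\tau z_s$ exist, their base points form a straight segment of length $h$, because $D$ is flat. During that time
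\begin{equation}\label{parallel}
\rho(\Phi_\tau z_h)\le\rho(\Phi_\tau z_s)+h\quad\text{for all }s\in[0,h].
\end{equation}
Let $t\ge0$ be a time at which $\Phi_tz_0$ is defined. We claim that
\begin{equation}\label{claim}
\Delta(z_h)\le\frac{\rho(\Phi_tz_0)+h}{\ep}+\frac tL.
\end{equation}
If every $\Phi_tz_s$ is defined, use \eqref{parallel} with $s=0$ and $\tau=t$. Otherwise the forward lifetime of $z_s$, which is lower semicontinuous in $s$, attains a minimum $t'\le t$ at some $s$. For this $s$ we have $\rho(\Phi_\tau z_s)\to0$ as $\tau\uparrow t'$, and \eqref{parallel} gives $\Delta(z_h)\le h/\ep+t'/L$. So \eqref{claim} holds in both cases. Negative times are treated in the same way, and we conclude that $\Delta(z_h)\le\Delta(z_0)+h/\ep$. Exchanging the endpoints gives the Lipschitz bound.

Finally suppose that $\chi(z)<1$ and $\rho(z)\ge3\ep$. There is a time $|t|<2L$ with $\rho(\Phi_tz)<2\ep$. Since the speed is one, the trajectory spends a time at least $\ep$ in $\{\rho<3\ep\}$ between $0$ and $t$. By Markov's inequality, the invariance of $\mu$ and \eqref{codim},
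$$
\mu\{\chi<1\}\le\Big(1+\frac{4L}{\ep}\Big)\mu\{\rho<3\ep\}\le C\ep L.\qedhere
$$
\end{proof}

These two lemmas give the approximations that we need.

\begin{proposition}\label{approx}
Let $f$ solve \eqref{eigen} with $|f|\le1$. There are numbers $\eta=\eta(\ep)\ge\ep$ with $\eta\to0$ as $\ep\to0^+$, and functions $w_\ep\in\cT$ supported over $D_\ep$, such that $w_\ep\to f$ in $L^2$ and
\begin{equation}\label{three}
\|(X-i\lambda)w_\ep\|\le\frac{C\ep}{\sqrt\eta},\qquad\|\nabla w_\ep\|\le\frac{C\sqrt\eta}{\ep},\qquad\|\nabla S_\ep f\|_\ep\le\frac\eta\ep.
\end{equation}
\end{proposition}

\begin{proof}
Put $\eta:=\ep+\ep\|\nabla S_\ep f\|_\ep$. It tends to zero by Lemma \ref{mollify}(a), and the third bound is immediate. Take $\chi$ from Lemma \ref{cutoff} with $L=\eta/\ep$ and let $w_\ep:=\chi S_\ep f$.

We have $|S_\ep f|\le1$ and $\mu\{\chi<1\}\le C\eta$, so $w_\ep\to f$. The derivatives of $\chi$ vanish almost everywhere on $\{\chi=1\}$, and therefore
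$$
\|X\chi\|\le\frac{C\sqrt\eta}{L}=\frac{C\ep}{\sqrt\eta}\mand\|\nabla\chi\|\le\frac{C\sqrt\eta}{\ep}.
$$
By Lemma \ref{mollify}(b), $(X-i\lambda)S_\ep f=0$. Thus $(X-i\lambda)w_\ep=(X\chi)S_\ep f$, which gives the first bound. The second follows from $\|\nabla w_\ep\|\le\|\nabla\chi\|+\eta/\ep$.
\end{proof}

\begin{remark}
The product of the first and second bounds in \eqref{three} is bounded but not small. The product of the first and third tends to zero. The next proof uses the former for compactness and the latter to identify the limit.
\end{remark}

\section{Rigidity and ergodicity}\label{rigid sec}

\subsection{The limiting argument}

\begin{proposition}\label{rigid}
Every bounded solution of \eqref{eigen} satisfies $\nabla f=i\lambda vf$.
\end{proposition}

\begin{proof}
Normalize so that $|f|\le1$, fix $K$, and take $w_\ep$ from Proposition \ref{approx}. Smooth once more by putting $W_\ep:=S_\ep w_\ep\in\cT$. By Lemma \ref{mollify}, $W_\ep\to f$ in $L^2$, and $W_\ep$ obeys the first two bounds in \eqref{three}. Since $\ep/\sqrt\eta\le\sqrt\ep$, both $Xw_\ep$ and $XW_\ep$ converge to $i\lambda f$ in $L^2$.

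First apply \eqref{main id} with $u=w=W_\ep$. By \eqref{bounds},
$$
P(W_\ep,W_\ep)\le\|XW_\ep\|^2+C_K\|(X-i\lambda)W_\ep\|\,\|\nabla W_\ep\|,
$$
and the right side is bounded as $\ep\to0^+$. By \eqref{coercive}, $P$ is a nonnegative Hermitian form on $\cT$. Let $\mathcal K$ be the Hilbert space obtained by factoring out its null vectors and completing. Along some sequence $\ep\to0^+$, the vectors $W_\ep$ converge weakly in $\mathcal K$ to a limit $W$. All limits below are taken along this sequence.

We now compute the norm of $W$. For fixed $\ep$, Lemma \ref{mollify}(c) gives
$$
P(W_\ep,W)=\lim_{\ep'\to0^+}P(W_\ep,W_{\ep'})=\lim_{\ep'\to0^+}P(w_\ep,S_\ep W_{\ep'})=P(w_\ep,S_\ep f).
$$
The last step holds because $u\mapsto P(w_\ep,S_\ep u)$ is continuous on $L^2$, by \eqref{bounds} and Lemma \ref{mollify}(a). Apply \eqref{main id} to the pair $w_\ep$, $S_\ep f$. Since $(X-i\lambda)S_\ep f=0$ near the support of $w_\ep$,
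$$
P(w_\ep,S_\ep f)=Q(Xw_\ep,i\lambda S_\ep f)+\tfrac12\ip{(X-i\lambda)w_\ep}{MS_\ep f}.
$$
The first term tends to $\lambda^2Q(f,f)$. By \eqref{bounds} and \eqref{three}, the second is at most $C_K\sqrt\eta$ in modulus, so it tends to zero. Hence
\begin{equation}\label{norm W}
P(W,W)=\lim_{\ep\to0^+}P(W_\ep,W)=\lambda^2Q(f,f)\le\lambda^2\|f\|^2.
\end{equation}

By \eqref{coercive}, the map $Ju:=(\nabla u_n)_{n\le K-2}$ extends to a contraction from $\mathcal K$ into $L^2$. So $JW_\ep$ converges weakly to $JW$. It also converges to $(\nabla f_n)_{n\le K-2}$ in distributions, because $W_\ep\to f$. Thus \eqref{norm W} gives
$$
\sum_{n\le K-2}\|\nabla f_n\|^2\le\lambda^2\|f\|^2.
$$
The right side does not depend on $K$. Letting $K\to\infty$, we find that $\nabla f\in L^2$ and
$$
\|\nabla f\|^2\le\lambda^2\|f\|^2=\|v\cdot\nabla f\|^2.
$$
So the component of $\nabla f$ orthogonal to $v$ vanishes, and $\nabla f=v\,Xf=i\lambda vf$.
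\end{proof}

\subsection{Billiards in polyhedra}
Let $\cG\subset O(d)$ be the closure of the group generated by the linear reflections $R_H$, where $H$ runs over the walls. Our first main theorem says that $\cG$ is the only obstruction to ergodicity.

\begin{theorem}\label{poly thm}
Let $\Omega\subset\R^d$, $d\ge2$, be a polyhedron.
\begin{enumerate}
\item[(a)] A function $f\in L^2(\Omega\times\Sp)$ is invariant under the billiard flow if and only if $f(x,v)=h(v)$ almost everywhere for some $\cG$-invariant $h$.
\item[(b)] The billiard flow has no eigenfunction with frequency $\lambda\ne0$.
\end{enumerate}
In particular, the flow is weakly mixing if $\cG$ is transitive on $\Sp$, and it is not ergodic otherwise.
\end{theorem}

\begin{proof}
A $\cG$-invariant function of $v$ is clearly invariant under the flow. Conversely, let $f$ be an eigenfunction with frequency $\lambda\in\R$. Since $|f|$ is invariant, we may replace $f$ by $f/(1+|f|)$ and assume that it is bounded. From here on we use only that its lift solves \eqref{eigen}.

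By Proposition \ref{rigid}, $\nabla(e^{-i\lambda v\cdot x}f)=0$ in every chart. The set $\Omega\setminus\Sigma$ is connected, so $f$ agrees on $\Omega\times\Sp$ with
$$
F(x,v):=h(v)e^{i\lambda v\cdot x}
$$
for some bounded $h$. We regard $F$ as a function on all of $\R^d\times\Sp$. In a chart across a wall $H$, the lift of $f$ equals $F(x,v)$ on one side and $F(\sigma_Hx,R_Hv)$ on the other. Both expressions are $e^{i\lambda v\cdot x}$ times a function of $v$, and Proposition \ref{rigid} says that these two functions of $v$ coincide. Therefore
\begin{equation}\label{equivariant}
F(\sigma_Hx,R_Hv)=F(x,v)\quad\text{for all }x\in\R^d\text{ and almost all }v.
\end{equation}
If $\lambda=0$, this says that $h\circ R_H=h$. As $O(d)$ acts continuously on $L^2(\Sp)$, we get (a).

Let $\lambda\ne0$, and let $\Gamma$ be the group of isometries generated by the $\sigma_H$. Every orbit of $\Gamma$ is unbounded. If not, the circumcenter $x_0$ of a bounded orbit would be fixed by $\Gamma$, and so would lie on every wall. A generic ray from $x_0$ through a point of $\Omega$ would then never meet $\partial\Omega$ beyond that point, although $\Omega$ is bounded.

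By \eqref{equivariant}, the function $x\mapsto\|F_n(x,\cdot)\|_{L^2(\Sp)}$ is constant on orbits of $\Gamma$. On the other hand, $\int_\Sp\psi(v)e^{i\lambda v\cdot x}dv\to0$ as $|x|\to\infty$ for every $\psi\in L^1(\Sp)$. This holds for smooth $\psi$ by stationary phase and in general by density. Since $\cY_n$ is finite dimensional, $\|F_n(x,\cdot)\|_{L^2(\Sp)}\to0$ as $|x|\to\infty$. Hence $F_n=0$ for all $n$, which proves (b).

The last assertion follows because a flow is weakly mixing exactly when its only eigenfunctions are the constants.
\end{proof}

\subsection{Hard chains}
It remains to find $\cG$ for the table \eqref{table}. Every facet of $\Omega_N$ is normal to some $\alpha_j$. In the coordinates $y_j=\alpha_j\cdot x$ the table is $\{\sum_j y_j=0,\ a<y_j<b\}$, which is symmetric under permutations, so every $\alpha_j$ occurs. Thus $\cG$ is the closed group generated by the reflections along $\alpha_1,\dots,\alpha_N$, and it depends only on the masses.

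We use two published facts about a closed subgroup of $O(d)$ which acts irreducibly and is the closure of a group generated by reflections.
\begin{enumerate}
\item[(R1)] If it is infinite, it is all of $O(d)$ \cite{EP}.
\item[(R2)] If it is finite and $d\ge5$, it is a Weyl group of type $A$, $B$, $D$ or $E$. Hence the angle $\vartheta$ between two distinct mirrors satisfies $4\cos^2\vartheta\in\{0,1,2\}$ \cite[Chapter 2]{Humphreys}.
\end{enumerate}

\begin{theorem}\label{chain thm}
Let $V$ be hard, and consider \eqref{FPUT} in the center of mass frame at any energy $E>0$.
\begin{enumerate}
\item[(a)] For $N\ge3$, the motion is weakly mixing if $\cG$ is infinite, and it is not ergodic if $\cG$ is finite.
\item[(b)] For $N\ge6$, the group $\cG$ is infinite if and only if the masses are not all equal.
\item[(c)] If the masses are i.i.d.\ and their law has no atoms, then almost surely $\cG$ is infinite for every $N\ge3$.
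\end{enumerate}
\end{theorem}

\begin{proof}
Let $\vartheta_j$ be the angle between $\alpha_{j-1}$ and $\alpha_j$. From \eqref{roots},
\begin{equation}\label{angles}
\cos^2\vartheta_j=q_j(1-q_{j+1})>0,\quad\text{where}\quad q_j:=\frac{m(j-1)}{m(j-1)+m(j)}.
\end{equation}
If a subspace $U\subset\cE$ is invariant under $\cG$, then each $\alpha_j$ lies in $U$ or in $U^\perp$. Consecutive $\alpha_j$ are not orthogonal, so they all lie in the same one of the two. Since they span $\cE$, the action is irreducible. Now (a) follows from (R1) and Theorem \ref{poly thm}.

If the masses are equal, the reflections are transpositions of coordinates and $\cG$ is finite. If they are not, then some $q_j\ne1/2$, and multiplying \eqref{angles} around the ring gives
\begin{equation}\label{product}
\prod_{j=1}^N4\cos^2\vartheta_j=\prod_{j=1}^N4q_j(1-q_j)<1.
\end{equation}
So $0<4\cos^2\vartheta_j<1$ for some $j$. When $d=N-1\ge5$, (R2) shows that $\cG$ is infinite. This proves (b).

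With the other masses held fixed, $\cos^2\vartheta_1$ is strictly increasing in $m(2)$. Under the hypothesis of (c), $\vartheta_1/\pi$ is therefore almost surely irrational. The product of the two corresponding reflections then has infinite order.
\end{proof}

\begin{remark}
The original experiment \cite{FPU} used fixed ends. The same dichotomy holds there for $N\ge5$ moving particles. Now $\cE=\R^N$, the ends act as infinite masses, and \eqref{angles} holds with $q_1=1$ and $q_{N+1}=0$. For equal masses $\cG$ consists of signed permutations. Suppose that the masses are unequal and $\cG$ is finite. The numbers $4\cos^2\vartheta_j$ lie in $\{1,2\}$ by (R2), and their product is $4\prod_{j=2}^N4q_j(1-q_j)<4$. So all of them equal $1$, except possibly the $j$th. Solving \eqref{angles} inward from both ends shows that the $j$th equals $(1+1/j)(1+1/i)$, where $i=N+1-j$. This must be $2$, which forces $(i-1)(j-1)=2$ and $N=4$.
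\end{remark}

\begin{remark}
The lattice need not be one-dimensional. Take scalar displacements on $(\Z/n\Z)^s$, with $n\ge3$ and at least six sites, subject to $|u(i)-u(j)|<1$ along each edge. Every edge gives a wall, and $\cG$ is irreducible because the lattice is connected. If the masses are not all equal, \eqref{product} applies to some closed lattice line, so the motion is weakly mixing.
\end{remark}

\section{Equipartition}\label{equi sec}
We turn to smooth springs. Let $V\ge0$ be $C^2$ on an open interval, tend to infinity at its finite endpoints, and be infinite outside it. We call $V$ \emph{steep} if there are lengths $s_E>0$ and numbers $-\infty<a<0<b\le\infty$ such that, as $E\to\infty$,
$$
V_E(y):=E^{-1}V(\ell/N+s_Ey)
$$
tends to zero in $C^1_{\rm loc}(a,b)$ and tends to infinity uniformly outside each neighborhood of the closure of $(a,b)$. Three examples, all with $b=\infty$, are the following.
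\begin{center}
\begin{tabular}{llll}
Toda & $V(r)=e^{-r}+r-1$ & $s_E=\log E$ & $a=-1$\\
Morse & $V(r)=(1-e^{-r})^2$ & $s_E=\log E$ & $a=-1/2$\\
Lennard-Jones & $V(r)=(r^{-6}-1)^2$, $r>0$ & $s_E=1$ & $a=-\ell/N<0$
\end{tabular}
\end{center}

In \eqref{newton}, measure position in units of $s_E$, velocity in units of $\sqrt{2E}$ and time in units of $s_E/\sqrt{2E}$. The motion at energy $E$ is then the flow $\Phi^E_\tau$ given by
$$
x'=v,\qquad v'=-\tfrac12\nabla U_E(x),\qquad U_E(x):=\sum_jk(j)V_E(\alpha_j\cdot x),
$$
on the surface $|v|^2+U_E(x)=1$. For large $E$ these surfaces lie in a fixed compact subset of $\cE\times\cE$. Under the invariant microcanonical probability measure $\mu_E$, the position has density proportional to $(1-U_E)^{(d-2)/2}$ on $\{U_E<1\}$, and the velocity is uniform on the sphere of radius $\sqrt{1-U_E(x)}$. By dominated convergence, $\mu_E$ tends weakly to the measure $\mu$ on $\Omega_N\times\Sp$.

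\begin{theorem}\label{soft thm}
Let $V$ be steep and let the $k(j)$ be positive. Suppose that $\cG$ is infinite, for instance that $N\ge6$ and the masses are not all equal. Then for every continuous $\varphi:\cE\times\cE\to\R$,
\begin{equation}\label{soft limit}
\lim_{E,T\to\infty}\ \left\|\frac1T\int_0^T\varphi\circ\Phi_\tau^E\,d\tau-\int\varphi\,d\mu_E\right\|_{L^2(\mu_E)}=0,
\end{equation}
with no relation required between $E$ and $T$. The same limit holds as $E\to\infty$ for the infinite time average.
\end{theorem}

\begin{proof}
We may assume that $\int\varphi\,d\mu=0$, so that $\int\varphi\,d\mu_E\to0$. Let $\mathcal A$ be the time averaging operator in \eqref{soft limit}, and put $f_{E,T}:=\mathcal A^*\mathcal A\varphi$. These functions are uniformly bounded and
\begin{equation}\label{dual}
\|\mathcal A\varphi\|^2_{L^2(\mu_E)}=\int f_{E,T}\,\varphi\,d\mu_E.
\end{equation}
Any sequence with $E,T\to\infty$ has a subsequence along which $f_{E,T}\,\mu_E$ converges weakly. The limit is $f\mu$ for some bounded $f$. We will show that the lift of $f$ to $SD$ solves $Xf=0$. The proof of Theorem \ref{poly thm} then shows that $f$ is constant, since $\cG=O(d)$. So \eqref{dual} tends to zero along the subsequence, and \eqref{soft limit} follows.

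The derivative of $f_{E,T}$ along the flow is bounded by $C/T$. Hence, for each $C^1$ function $\psi(x,v)$,
\begin{equation}\label{weak}
\int f_{E,T}\Big(v\cdot\nabla\psi-\frac12\sum_ik(i)V_E'(\alpha_i\cdot x)\,\alpha_i\cdot\nabla_v\psi\Big)d\mu_E\longrightarrow0.
\end{equation}
We deduce that
\begin{equation}\label{weak limit}
\int f\,v\cdot\nabla\psi\,d\mu=0
\end{equation}
for two kinds of $\psi$. The first kind is supported, as a function of $x$, in a compact subset of $\Omega_N$. There all the forces in \eqref{weak} tend to zero uniformly. The second kind is supported in a small ball $B$ centered at a point of $\partial\Omega_N\setminus\Sigma$ on a wall $H$ with normal $\alpha_j$, and depends on $v$ only through its projection $v_\parallel$ onto $\alpha_j^\perp$. Then the term $i=j$ in \eqref{weak} vanishes identically, and the others tend to zero uniformly.

The first kind gives $Xf=0$ away from the walls. In the chart $B$ across $H$, it is enough to test against functions $\xi(x,v)$ which are smooth and compactly supported in $x$ and polynomial in $v$. After folding, this amounts to \eqref{weak limit} for
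$$
\psi(x,v):=\xi(x,v)+\xi(\sigma_Hx,R_Hv).
$$
Split $\psi$ into its even and odd parts under $v\mapsto R_Hv$. The even part is a polynomial in $v_\parallel$ and in the square of the normal velocity. On $\Sp$ that square equals $1-|v_\parallel|^2$, so the even part agrees there with a function of the second kind. The odd part vanishes for $x\in H$. Cutting it off near $H$ approximates it by functions of the first kind, with convergence of the $x$-gradients in $L^1(\mu)$. So \eqref{weak limit} holds for both parts, and $Xf=0$ on $SD$.

Finally, the infinite time average of $\varphi$ is the orthogonal projection of $\mathcal A\varphi$ onto the invariant functions. Its norm is at most that of $\mathcal A\varphi$, which gives the last assertion.
\end{proof}

We can now answer the question about modes. For a unit vector $e\in\cE$ let
$$
\overline K_e:=\lim_{t\to\infty}\frac1t\int_0^t\tfrac12\big(e\cdot\dot x(s)\big)^2ds,
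$$
in the original units. When $e$ is a normal mode of the linear lattice, this is the average kinetic energy of that mode.

\begin{corollary}\label{equi cor}
Suppose that $\cG$ is infinite, and let $e\in\cE$ be a unit vector. If $V$ is hard, then $\overline K_e=E/(N-1)$ for almost every initial condition of energy $E$. If $V$ is steep, then for every $\delta>0$,
$$
\lim_{E\to\infty}\mu_E\left\{\Big|\overline K_e-\frac{E}{N-1}\Big|>\delta E\right\}=0.
$$
\end{corollary}

\begin{proof}
The mean of $\varphi=(e\cdot v)^2$ over $\Sp$ is $1/(N-1)$. In the hard case, apply Theorem \ref{chain thm} and Birkhoff's theorem. In the steep case, apply Theorem \ref{soft thm} and Chebyshev's inequality.
\end{proof}

\begin{remark}
The initial conditions in which one long wave mode carries at least $99\%$ of the energy, in kinetic form, have $\mu_E$-measure bounded away from zero as $E\to\infty$. So Corollary \ref{equi cor} remains true after conditioning on them. The Toda lattice with identical masses and springs is integrable at every energy, whereas for $N\ge6$ Theorem \ref{soft thm} applies as soon as one mass is changed.
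\end{remark}

\section{Conclusion}\label{conc}
For the chains considered here, the description of the motion over infinite times is statistical, and the statistics are microcanonical. This is exact for hard interactions and asymptotic at high energy for steep ones. The masses enter only through the group generated by the collisions. No exponential instability is used, and the one geometric fact that matters is that multiple collisions have codimension two.

Several questions remain. The proof passes through weak limits, so it does not say how long a wave takes to thermalize, nor whether the flow is mixing. Theorem \ref{soft thm} does not exclude small islands of stability at finite energy, and it does not cover polynomial springs, whose high energy limit is not a billiard. Most importantly, the constant in Lemma \ref{cutoff} grows with $N$. An ergodic theorem that is uniform in $N$ would be needed to derive macroscopic wave equations for these chains at positive temperature, as has been done for the linear random lattice in \cite{BHO}.

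\begin{thebibliography}{99}
\bibitem{BHO} C.~Bernardin, F.~Huveneers and S.~Olla, Hydrodynamic limit for a disordered harmonic chain, arXiv:1710.08848.
\bibitem{CF1} G.~Casati and J.~Ford, Stochastic transition in the unequal-mass Toda lattice, Phys. Rev. A 12 (1975).
\bibitem{CF2} G.~Casati and J.~Ford, Computer study of ergodicity and mixing in a two-particle, hard point gas system, J. Comput. Phys. 20 (1976).
\bibitem{ChF} J.~Chaika and G.~Forni, Weakly mixing polygonal billiards, arXiv preprint (2020).
\bibitem{EP} M.~L.~Eaton and M.~Perlman, Generating $O(n)$ with reflections, Pacific J. Math. 73 (1977), 73--80.
\bibitem{FPU} E.~Fermi, J.~Pasta and S.~Ulam (with M.~Tsingou), Studies of nonlinear problems, Los Alamos report LA-1940 (1955).
\bibitem{Forni} G.~Forni, Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus, Ann. of Math. 146 (1997).
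\bibitem{FM} G.~Forni and N.~Moll, Cohomological equation for geodesic flows on flat surfaces, preprint.
\bibitem{GK} V.~Guillemin and D.~Kazhdan, Some inverse spectral results for negatively curved $n$-manifolds, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{Gutkin} E.~Gutkin, Billiard dynamics: an updated survey with the emphasis on open problems, Chaos 22 (2012).
\bibitem{Humphreys} J.~E.~Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.
\bibitem{HMWW} H.~J.~Hupkes, J.~A.~McGinnis, R.~W.~S.~Westdorp and J.~D.~Wright, Radiating solitary waves in an FPUT lattice with random coefficients, arXiv:2509.20165.
\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, Ergodicity of billiard flows and quadratic differentials, Ann. of Math. 124 (1986).
\bibitem{MW} J.~A.~McGinnis and J.~D.~Wright, Using random walks to establish wavelike behavior in an FPUT system with random coefficients, arXiv:2104.00463.
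\bibitem{MW2} J.~A.~McGinnis and J.~D.~Wright, Approximation of (some) random FPUT lattices by KdV equations, arXiv:2308.06115.
\bibitem{OpenAI} OpenAI, preprints on triangular billiards with an irrational angle (2026), cited from memory.
\bibitem{PSU} G.~P.~Paternain, M.~Salo and G.~Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, Math. Ann. 363 (2015).
\bibitem{Rink} B.~Rink, Symmetry and resonance in periodic FPU chains, Comm. Math. Phys. 218 (2001).
\bibitem{Simanyi} N.~Sim\'anyi, Proof of the Boltzmann-Sinai ergodic hypothesis for typical hard disk systems, Invent. Math. 154 (2003).
\bibitem{Sinai} Ya.~G.~Sinai, Dynamical systems with elastic reflections, Russian Math. Surveys 25 (1970).
\bibitem{Spohn} H.~Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains, arXiv:1305.6412.
\end{thebibliography}

\end{document}
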